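\documentclass[10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\bx}{\boldsymbol{x}}
\newcommand{\bb}{\boldsymbol{b}}
\newcommand{\br}{\boldsymbol{r}}
\newcommand{\be}{\boldsymbol{e}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\pa}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Eff}{Eff}
\DeclareMathOperator{\vol}{vol}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{conj}{Conjecture}[section]
\newtheorem*{hyp}{Hypothesis (H)}
\theoremstyle{remark}
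\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\begin{document}

\title{The lower order terms in the Manin--Peyre conjectures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We propose a formula for the whole polynomial $P$ in the conjectural asymptotic $BP(\log B)$ for the number of rational points of bounded height on a Fano variety. It is a sum, over the Mori fibre spaces of the variety, of analytically continued Batyrev--Tschinkel constants whose poles cancel. We prove this formula, together with the Manin--Peyre and Batyrev--Manin conjectures with a power-saving error term, for every smooth projective split variety over $\Q$ whose Cox ring is defined by an equation $x_1\cdots x_k+y_1\cdots y_l+G(z)=0$, where $G$ is an arbitrary non-zero polynomial. For general varieties we deduce it from an equidistribution hypothesis. We also express the second coefficient of $P$ through Euler--Kronecker type constants of the extremal divisors, and we compute it for the threefold $x_1y_2y_3+x_2y_1y_3+x_3y_1y_2=0$ in $\PP^2\times\PP^2$.
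\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $V$ be a smooth Fano variety over a number field $\Bbbk$, with $V(\Bbbk)$ Zariski dense. We write $\rho$ for the rank of $\Pic(V)$ and $\kappa$ for the anticanonical class. A choice of adelic metrics on a basis of $\Pic(V)$ gives a height $H_L$ for every $L\in\Pic(V)_\R$. For a set $\cU\subseteq V(\Bbbk)$ we put
\[
N(L,B):=\#\{y\in\cU\mid H_L(y)\leqslant B\}.
\]
The conjectures of Manin \cite{FMT} and Peyre \cite{P1} are expected to hold in the following strong form (see \cite{Bro}, and \cite{LST} for the role of thin sets).

\begin{conj}[\textbf{Strong Manin--Peyre conjecture}]\label{c1}
There are a set $\cU\subseteq V(\Bbbk)$ with thin complement, a real number $\delta>0$ and a polynomial $P$ of degree $\rho-1$, whose leading coefficient is Peyre's constant, such that
\[
N(\kappa,B)=BP(\log B)+O(B^{1-\delta}).
\]
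\end{conj}

This identifies only one of the $\rho$ coefficients of $P$. The meaning of the others was asked for by La Bret\`eche and Browning \cite{BrB} and by Browning \cite[\S2]{Bro}. The question was raised again by Bettin and Destagnol \cite{BD}. They proved an asymptotic of this shape for the subvarieties of $\PP^2\times\PP^2$ and of $(\PP^1)^3$ given by
\begin{equation}\label{eq}
x_1y_2y_3+x_2y_1y_3+x_3y_1y_2=0,
\end{equation}
and suggested them as test cases. In this paper we propose an answer, and we prove it for a class of varieties of unbounded dimension and Picard rank which contains the crepant resolutions of those two.

Let $\cN$ be the dual of $\Pic(V)_\R$ and let $C\subset\cN$ be the dual of the effective cone $\Eff(V)$. Let $c_1,\dots,c_r$ be the generators of the extremal rays of $C$, normalised by $\pa{\kappa}{c_i}=1$. These rays come from the Mori fibre spaces at which a minimal model program for $V$ can end \cite[Corollary 1.3.5]{BCHM}. For a big class $L$ we put
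\[
a_i(L):=1/\pa{L}{c_i}.
\]
The invariant $a(L)$ of Batyrev and Manin \cite{BM} is the largest of these numbers, and $b(L)$ is the dimension of the span of the $c_i$ for which it is attained. If $u$ lies in the relative interior of the facet $\Eff(V)\cap c_i^\perp$, then $a(\kappa+u)=b(\kappa+u)=1$. Batyrev and Tschinkel \cite{BT2} predict in this case that
\begin{equation}\label{Theta}
\Theta_i(u):=\lim_{B\to\infty}N(\kappa+u,B)/B
\end{equation}
exists and is a sum of Tamagawa numbers over the fibres of the $i$-th fibration. We propose that these leading constants, which belong to other heights, determine all the lower order terms for the anticanonical height.

\begin{conj}[\textbf{The sum over Mori fibre spaces}]\label{c2}
For a suitable $\cU$ with thin complement, the limits \eqref{Theta} exist and each $\Theta_i$ continues meromorphically to a neighbourhood of $0$ in $c_i^\perp\otimes\C$. There is $\delta>0$ such that
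\begin{equation}\label{recipe}
N(L,B)=\sum_{i=1}^r\Theta_i\big(a_i(L)L-\kappa\big)B^{a_i(L)}+O(B^{1-\delta})
\end{equation}
uniformly for $B\geqslant1$ and $L$ in a neighbourhood of $\kappa$. Here the terms are finite when the $a_i(L)$ are distinct, and their sum extends holomorphically to all $L$ near $\kappa$. In particular
\begin{equation}\label{Pformula}
P(Y)=\lim_{L\to\kappa}\ \sum_{i=1}^r\Theta_i\big(a_i(L)L-\kappa\big)\,e^{(a_i(L)-1)Y}.
\end{equation}
\end{conj}

A model is the main term $\zeta(\beta/\alpha)B^{1/\alpha}+\zeta(\alpha/\beta)B^{1/\beta}$ for the number of solutions of $m^\alpha n^\beta\leqslant B$, which tends to $B(\log B+2\gamma-1)$ as $\alpha,\beta\to1$. The idea of encoding a polynomial by shifted terms with cancelling poles is borrowed from the conjectures for moments of $L$-functions \cite{CFKRS} and from Brion's formula for polytopes \cite{Bri}.

We now describe our class of varieties. Let $V$ be a smooth, projective and geometrically integral variety over $\Q$, not necessarily Fano. Assume that it is \emph{split}, meaning that $\Pic(V)=\Pic(V_{\overline\Q})\cong\Z^\rho$. We say that $V$ is \emph{of ternary type} if its Cox ring is $\Q[x_1,\dots,x_n]/(\Psi)$, where the $x_j$ are homogeneous of non-zero degrees $D_j\in\Pic(V)$ and $\Psi$ is a homogeneous polynomial of the shape
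\begin{equation}\label{Psi}
\Psi=a_1\prod_{j\in I_1}x_j+a_2\prod_{j\in I_2}x_j+G\big((x_j)_{j\in I_3}\big).
\end{equation}
Here $I_1,I_2,I_3$ is a partition of $\{1,\dots,n\}$ into non-empty sets, $a_1,a_2$ are non-zero integers, and $G$ is \emph{any} non-zero polynomial with integer coefficients. Some variables of $I_3$ may be absent from $G$. We let $U\subset V$ be the open set $x_1\cdots x_nG\neq0$ and we take $\cU=U(\Q)$. Our arguments also apply to split toric varieties, for which $\Psi=0$ and $U$ is the open set $x_1\cdots x_n\neq0$. We allow all adelic metrics which are Lipschitz at the real place and locally constant at the finite places.

\begin{theo}\label{t1}
Let $V$ be a smooth projective split variety over $\Q$ which is of ternary type or toric.
\begin{enumerate}
\item[(i)] For every big $L\in\Pic(V)_\R$ there are $\delta_L>0$ and a polynomial $P_L$ of degree $b(L)-1$ such that
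\begin{equation}\label{BMform}
N(L,B)=B^{a(L)}P_L(\log B)+O\big(B^{a(L)-\delta_L}\big).
\end{equation}
The leading coefficient of $P=P_\kappa$ is Peyre's constant.
\item[(ii)] All the assertions of Conjecture~\ref{c2} hold for $\cU=U(\Q)$. For $u$ in the relative interior of $\Eff(V)\cap c_i^\perp$ one has the convergent expansion
\begin{equation}\label{Thetaloc}
\Theta_i(u)=2^{-\rho}\sum_{\bb}\sigma_\infty(\bb,u)\prod_p\sigma_p(\bb,u),
\end{equation}
where $\bb$ runs over the integral values of the variables $x_j$ with $\pa{D_j}{c_i}=0$, and the $\sigma_v$ are the local densities \eqref{sigma} of the corresponding fibre.
\end{enumerate}
\end{theo}

Thus \eqref{Pformula} and \eqref{Thetaloc} give every coefficient of $P$ in terms of local densities. Part (i) is known for toric varieties \cite{BT1,Br,CLT}. The following varieties are of ternary type.

\begin{itemize}
\item The crepant resolutions of the three varieties defined by \eqref{eq} in $\PP^5$, $\PP^2\times\PP^2$ and $(\PP^1)^3$. For $L=\kappa$ and the standard heights, \eqref{BMform} is proved in \cite{BBS1} and \cite{BD}; see also \cite{BBS2}.
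\item The spherical Fano varieties of semisimple rank one and type $T$ studied by Blomer, Br\"udern, Derenthal and Gagliardi \cite{BBDG}, for which $|I_1|=|I_2|=2$ and $G$ is a monomial. They obtain the leading term for $L=\kappa$, under combinatorial conditions which are checked in each example.
\item The resolution of the cubic surface of type $2\mathbf A_2+\mathbf A_1$, with relation $\eta_1\eta_6\eta_8+\eta_9\eta_{10}+\eta_3\eta_5\eta_7^2$. Le Boudec \cite{LB} obtained the leading term with a relative error $O(\log\log B/\log B)$, using the distribution of the ternary divisor function in arithmetic progressions.
\item The quadric bundles $x_1x_2+x_3x_4+x_5^2F(z)=0$ over a projective space, for any non-singular form $F$. In particular the class contains families with moduli.
\end{itemize}

The second coefficient has a simpler description. We give $\cN$ and its rational subspaces the Lebesgue measures determined by the lattice dual to $\Pic(V)$. For a face $F$ of $C$ we put $\chi_F(L):=\int_Fe^{-\pa Lt}\dd t$. Then Peyre's constant for our varieties is $\alpha\tau$, where $\alpha=\chi_C(\kappa)/(\rho-1)!$ and $\tau$ is the Tamagawa number. Let $\E_v$ denote the mean over $V(\Q_v)$ for the local Tamagawa measure.

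\begin{theo}\label{t2}
Let $V$ be as in Theorem~\ref{t1}, with $\rho\geqslant2$. Assume that each extremal ray of $\Eff(V)$ contains $D_j$ for exactly one index $j$, and that this class is primitive. Let $J$ be the set of these indices. For $j\in J$ put $\lambda_j:=\chi_{C\cap D_j^\perp}(\kappa)/\chi_C(\kappa)$ and
\begin{equation}\label{gammaj}
\gamma_j:=\gamma+\E_\infty\log\|x_j\|_\infty+\sum_p\Big(\frac{\log p}{p-1}+\E_p\log\|x_j\|_p\Big),
\end{equation}
where $\gamma$ is Euler's constant. Then $\sum_{j\in J}\lambda_jD_j=\kappa$ and
\[
P(Y)=\alpha\tau\Big(Y^{\rho-1}+(\rho-1)\Big(\sum_{j\in J}\lambda_j\gamma_j-1\Big)Y^{\rho-2}+\cdots\Big).
\]
\end{theo}

Proposition~\ref{second} below gives the second coefficient without any assumption on the extremal rays. For the threefold of \cite{BBS2,BD} we obtain the following.

\begin{theo}\label{t3}
The number of rational points on \eqref{eq} in $\PP^2\times\PP^2$ with non-zero coordinates and height $\max_i|x_i|^2\max_i|y_i|\leqslant B$ is $BP(\log B)+O(B^{1-\delta})$, with
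\[
P(Y)=\frac{\mathcal I}{144}\prod_p\Big(1-\frac1p\Big)^5\Big(1+\frac5p+\frac5{p^2}+\frac1{p^3}\Big)\cdot\big(Y^4+4\mathfrak c\,Y^3+\cdots\big),
\]
\[
\mathfrak c=7\gamma-2+\frac{\mathcal J}{\mathcal I}+\sum_p\frac{\log p}{p-1}\Big(\frac2{p+1}+\frac{5(3p+1)}{p^2+4p+1}\Big).
\]
Here, with $[u]:=\max(1,|u|)$,
\[
\mathcal I=\iint_{\R^2}\frac{\dd u_1\dd u_2}{[u_1][u_2][u_1+u_2]},\qquad
\mathcal J=\iint_{\R^2}\frac{2\log|u_1|-3\log[u_1]}{[u_1][u_2][u_1+u_2]}\dd u_1\dd u_2 .
\]
\end{theo}

One has $\mathcal I=\pi^2+24\log2-3$ by \cite[\S3]{BD}, and the leading coefficient is the one found there.

Finally, we reduce Conjecture~\ref{c2} for general varieties to a statement about leading terms only. Let $V$ be a smooth, projective and geometrically integral variety over a number field, with $\Pic(V)\cong\Z^\rho$ and $\kappa$ big. Assume that $\Eff(V)$ is generated by finitely many effective divisors and that $\cU$ avoids them. Define $h(y)\in\cN$ by $H_L(y)=e^{\pa L{h(y)}}$, and consider the measure
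\[
\nu:=\sum_{y\in\cU}H_\kappa(y)^{-1}\delta_{h(y)}
\]
on $\cN$. For a measure $\nu'$ and a test function $\phi$ we write $\nu'[\phi](t):=\int\phi(v-t)\dd\nu'(v)$.

\begin{hyp}
There are an integer $m$ and, for each non-zero face $F$ of $C$, a positive Radon measure $\nu_F$ on $\cN$, invariant under translation by the span of $F$, with the following property. Every $c$ in the relative interior of $F$ lies in an open cone $\Gamma\subseteq\cN$ such that, for some $\delta>0$,
\begin{equation}\label{H}
\nu[\phi](t)=\nu_F[\phi](t)+O\big(\|\phi\|_{\mathcal C^m}\,e^{-\delta|t|}\big)
\end{equation}
for all $t\in\Gamma$ and all smooth $\phi$ supported in the unit ball. Moreover $\nu_C=\tau\dd t$ with $\tau>0$.
\end{hyp}

For $F=C$ this is a power-saving form of Peyre's question on ``all the heights'' \cite[Question 4.8]{P2}. A point with $h(y)$ close to a proper face $F$ has small height for the effective divisors orthogonal to $F$, so it lies on one of a few fibres of the map which they define. For such faces, \eqref{H} asks for Peyre's statement on these fibres, with some polynomial uniformity. The cone $\Gamma$ may be arbitrarily narrow and $\delta$ arbitrarily small.

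\begin{theo}\label{t4}
Assume Hypothesis {\rm(H)}. Then \eqref{BMform} holds for every big $L$, with $\deg P_L=b(L)-1$, and $P_\kappa$ has leading coefficient $\alpha\tau$. All the assertions of Conjecture~\ref{c2} hold for $\cU$, with
\begin{equation}\label{Thetanu}
\Theta_i(u)=\int_{\pa{\kappa+u}{t}\leqslant0}e^{\pa\kappa t}\dd\nu_F(t),\qquad F=\R_{\geqslant0}c_i.
\end{equation}
\end{theo}

\begin{remark}
Conjecture~\ref{c2} remains open in general, and (H) is not known for any smooth cubic surface. We state the conjecture for Fano varieties only, since Manin's conjecture can fail for almost Fano varieties \cite{LT}. We make no attempt to optimise the savings.
\end{remark}

Passages from boxes to height balls have been carried out by hyperbola methods \cite{BB,PS} and by multiple Mellin integrals \cite{BBDG}. Bongiorno \cite{Bo} and Takloo-Bighash, Tanimoto and Tschinkel \cite{TTT} derive the leading term from multi-height counts, for toric varieties and for equivariant compactifications respectively. For the leading term the boundary of $C$ can be discarded, whereas the lower order terms come from this boundary. We treat it through one observation. The operator $\partial_{c_1}\cdots\partial_{c_r}$ annihilates every $\nu_F$, since each non-zero face contains some $c_i$. Under (H) it therefore annihilates $\nu$ up to an exponentially small error. This continues the height zeta function in $\rho$ variables across the boundary of $\Eff(V)$, with at most simple poles along the hyperplanes $c_i^\perp$, and \eqref{recipe} is the sum of the residues. For toric varieties a continuation of this shape was obtained by harmonic analysis in \cite{CLT}.

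To verify (H) we only need to count in boxes in which all the monomials of $\Psi$ have the same size. We freeze the variables which are small and apply the circle method to the others. The use of the circle method in such lopsided but balanced boxes follows \cite{BBDG}.

Section~\ref{descent} sets up the descent and defines the measures $\nu_F$. Section~\ref{boxes} contains the circle method, and Section~\ref{geom} identifies the constants. Theorem~\ref{t4} is proved in Section~\ref{pt4}, which is independent of these three sections. Theorems~\ref{t1} and~\ref{t2} are proved in Section~\ref{pt1}, and Theorem~\ref{t3} in Section~\ref{pt3}.

\section*{Notations}
We fix Euclidean norms on $\Pic(V)_\R$ and $\cN$ which are dual to each other. The span of a face $F$ is denoted by $\langle F\rangle$. The measure $\nu_F$ is the product of the Lebesgue measure on $\langle F\rangle$ and of a measure $\overline\nu_F$ on $\cN/\langle F\rangle$, and for $u\in F^\perp$ we put
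\[
Z_F(u):=\int_{\cN/\langle F\rangle}e^{-\pa ut}\dd\overline\nu_F(t).
\]
A box is a product of bounded intervals. We write $\mathrm e(\theta)=e^{2\pi i\theta}$, and $\mu$ is the M\"obius function. Estimates containing $\eps$ hold for all $\eps>0$. Implied constants may depend on $\eps$, on $V$ and on the metrics.

\section{The descent on the universal torsor}\label{descent}

Let $V$ be as in Theorem~\ref{t1}. Let $D$ be the degree of $\Psi$, with $D=0$ in the toric case.

\subsection{The parametrization}
We recall some standard facts from \cite[\S\S1.6 and 3.3]{ADHL}. The cone $\Eff(V)$ is generated by the $D_j$. Fix a very ample class and let $\mathcal M$ be the finite set of monomials of that degree. The universal torsor $\cT$ is the open subset of $\{\Psi=0\}\subseteq\mathbb A^n$ on which some element of $\mathcal M$ does not vanish. It is a torsor over $V$ under the torus $T$ with character group $\Pic(V)$, which acts on $x_j$ through $D_j$. It carries the gauge form $\varpi=\dd x_1\cdots\dd x_n/\dd\Psi$ (or $\dd x_1\cdots\dd x_n$ if $\Psi=0$), on which $T$ acts through
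\[
\kappa=D_1+\dots+D_n-D.
\]
If $\Psi\neq0$, then $\kappa=\frac12\sum_{j\in I_1\cup I_2}D_j+\sum_{j\in I_3}D_j$. Hence $\kappa$ is big in both cases.

For $\theta\in T(\Q_v)$ let $\log|\theta|_v\in\cN$ be the form $L\mapsto\log|L(\theta)|_v$. For $t\in\cN$ let $e^t\in T(\R)$ be the element which multiplies $x_j$ by $e^{\pa{D_j}t}$. The metrics amount to maps $h_v:\cT(\Q_v)\to\cN$ with
\[
h_v(\theta\bx)=h_v(\bx)+\log|\theta|_v.
\]
A section $s$ of degree $L$ has norm $\|s\|_v=|s(\bx)|_ve^{-\pa L{h_v(\bx)}}$, and $h(y)=\sum_vh_v(\bx)$ for any rational lift $\bx$ of $y$. We also write $h=\sum_vh_v$ on adelic points. The map $h_\infty$ is locally Lipschitz, and it is proper because $V(\R)$ is compact.

For squarefree $d$ we write $d\mid\mathcal M(\bx)$ if $d$ divides the values at $\bx$ of all the elements of $\mathcal M$. No variable divides all the elements of $\mathcal M$, since a very ample class has no base points. Therefore
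\begin{equation}\label{two}
p\mid\mathcal M(\bx)\quad\Longrightarrow\quad p\text{ divides at least two coordinates of }\bx.
\end{equation}

\begin{lemma}\label{param}
There are an integer $q_0\geqslant1$ and compact open sets $\Omega_p\subseteq\cT(\Q_p)\cap\Z_p^n$ with the following properties.
\begin{enumerate}
\item[(a)] The fibres of $\Omega_p\to V(\Q_p)$ are single $T(\Z_p)$-orbits. Each point of $V(\Q)$ has exactly $2^\rho$ rational lifts in $\Omega:=\prod_p\Omega_p$.
\item[(b)] If $p\nmid q_0$, then $\Omega_p=\{\bx\in\Z_p^n\mid\Psi(\bx)=0,\ p\nmid\mathcal M(\bx)\}$ and $h_p=0$ on $\Omega_p$.
\item[(c)] There is a set $\mathcal R$ of residue classes modulo $q_0$ such that $\prod_{p\mid q_0}\Omega_p$ consists of the zeros of $\Psi$ in these classes. On the class $\br\in\mathcal R$, the sum $\sum_{p\mid q_0}h_p$ takes a constant value $h_{\br}$.
\end{enumerate}
\end{lemma}

\begin{proof}
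Outside finitely many primes, $\cT\to V$ extends to a torsor over a smooth projective model which defines the metrics. At these primes we define $\Omega_p$ by (b). At any other prime, we partition $V(\Q_p)$ into finitely many compact open sets over which the torsor has a continuous section, and we take the $T(\Z_p)$-orbits of these sections. Some cocharacter of $T$ is positive on every $D_j$, so a translate of this set lies in $\Z_p^n$. We call it $\Omega_p$. By compactness, (c) holds if $q_0$ is a large power of the product of these primes. The last assertion of (a) holds because $\Q$ has class number one and $T(\Z)=\{\pm1\}^\rho$.
\end{proof}

\subsection{The fibres attached to a face}\label{fibres}
Let $F$ be a non-zero face of $C$ and let $c$ be in its relative interior. The set
\[
S:=\{j\mid\pa{D_j}c=0\}
\]
depends only on $F$, and $\langle F\rangle$ is the orthogonal of the $D_j$ with $j\in S$. Let $\cT^\circ$ be the preimage of $U$ in $\cT$. For $\bb\in\Z^S$ let $\cT_{\bb}\subseteq\cT^\circ$ be the subvariety $(x_j)_{j\in S}=\bb$. We only consider those $\bb$ for which it is non-empty. There are two cases.

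\emph{Case A: $\pa Dc>0$.} Every monomial of $\Psi$ has degree $D$, so it contains a variable outside $S$. Substituting $\bb$ in $\Psi$ thus gives a polynomial $\Psi_{\bb}$ which is again of the shape \eqref{Psi}, with a non-constant third part. We put $\varpi_{\bb}=\prod_{j\notin S}\dd x_j/\dd\Psi_{\bb}$.

\emph{Case B: $\pa Dc=0$.} All the variables occurring in $\Psi$ lie in $S$. Then $\cT_{\bb}$ is the complement of the coordinate hyperplanes in an affine space, and we put $\varpi_{\bb}=\prod_{j\notin S}\dd x_j$.

Let $m_{\bb}=\prod_v|\varpi_{\bb}|_v$ be the product measure on $\cT_{\bb}(\R)\times\prod_p(\cT_{\bb}(\Q_p)\cap\Z_p^n)$. It is well defined and gives finite mass to the sets with bounded real component. This is clear in Case B and is part of Lemma~\ref{circle} in Case A. We define
\begin{equation}\label{nuF}
\int\phi\dd\nu_F:=2^{-\rho}\sum_{\bb}\int_{\cT_{\bb}(\R)\times\Omega}\phi(h(\bx))\,e^{-\pa\kappa{h(\bx)}}\dd m_{\bb}(\bx).
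\end{equation}
If $\phi$ has compact support, then only finitely many $\bb$ contribute, since $h_\infty$ is proper. So $\nu_F$ is a Radon measure. For $t\in\langle F\rangle$,
\begin{equation}\label{scale}
e^t\text{ preserves }\cT_{\bb}(\R)\text{ and multiplies }|\varpi_{\bb}|_\infty\text{ by }e^{\pa\kappa t}.
\end{equation}
Hence $\nu_F$ is invariant under $\langle F\rangle$. When $F=\R_{\geqslant0}c_i$, the local densities of Theorem~\ref{t1} are
\begin{equation}\label{sigma}
\begin{split}
\sigma_\infty(\bb,u)&:=|\varpi_{\bb}|_\infty\big\{\bx\in\cT_{\bb}(\R)\mid\pa{\kappa+u}{h_\infty(\bx)}\leqslant0\big\},\\
\sigma_p(\bb,u)&:=\int_{\cT_{\bb}(\Q_p)\cap\Omega_p}e^{-\pa{\kappa+u}{h_p(\bx)}}\,|\varpi_{\bb}|_p .
\end{split}
\end{equation}

\section{The ternary equation in balanced boxes}\label{boxes}

In this section $\Psi$ is any polynomial of the shape \eqref{Psi}. Let $\mathcal Y$ be the variety $\Psi=0$, $x_1\cdots x_nG\neq0$. For $A\subseteq\Q_v^n$ let $\vol_v(A)$ be the volume of $A\cap\mathcal Y(\Q_v)$ for the form $\dd x_1\cdots\dd x_n/\dd\Psi$.

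\begin{lemma}\label{circle}
Let $0<\sigma\leqslant1$, let $K,R\geqslant2$ and let $X_1,\dots,X_n\geqslant R^\sigma$. Assume that $G$ is non-constant of degree at most $k$, that the coefficients of $\Psi$ are at most $K$ in absolute value, and that every monomial $\bx^{\be}$ of $\Psi$ satisfies $R/K\leqslant\prod_jX_j^{e_j}\leqslant KR$. Put $\Pi=X_1\cdots X_n$. Then for every box $\cB\subseteq\prod_j[-KX_j,KX_j]$, every $1\leqslant d\leqslant K$ and every $\br\in\Z^n$,
\[
\#\big(\mathcal Y(\Q)\cap\cB\cap(\br+d\Z^n)\big)=\vol_\infty(\cB)\prod_p\vol_p(\br+d\Z_p^n)+O\big(K^A\,\Pi\,R^{-1-\delta}\big).
\]
All the volumes are finite and the product converges absolutely. Moreover, for all $p$, $j$ and $l\geqslant0$,
\begin{equation}\label{padic}
\vol_p\{\bx\in\Z_p^n : p^l\mid x_j\}\ll K^Ap^{-l}.
\end{equation}
The numbers $A,\delta>0$ and the implied constants depend only on $n$, $k$ and $\sigma$.
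\end{lemma}

\begin{proof}
We write $\lesssim$ for $\ll K^{O(1)}$. We may assume that $G$ has degree exactly $k$. After splitting $\cB$, we may also assume that it meets no coordinate hyperplane. Put $\Pi_3=\prod_{j\in I_3}X_j$, so that $R\Pi_3\lesssim\Pi/R$.

We first drop the condition $G\neq0$. There are $\lesssim\Pi_3R^{-\sigma}$ zeros of $G$ in the box and $\lesssim R$ choices for the variables of $I_1$. The divisor bound then leaves $\lesssim R^\eps$ choices for those of $I_2$. So the solutions with $G=0$ are absorbed by the error term. It remains to evaluate
\[
\int_0^1S_1(\theta)S_2(\theta)S_3(\theta)\dd\theta,
\]
where $S_i$ is the exponential sum of the $i$-th part of \eqref{Psi} over the variables of $I_i$. Put $Q=R^{\sigma/10}$. The major arcs are the intervals $|\theta-a/q|\leqslant Q/R$ with $q\leqslant Q$ and $(a,q)=1$. They are disjoint for large $R$. For bounded $R$ the estimate is trivial once \eqref{tails} is known.

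\emph{The minor arcs.} By Parseval's identity and the divisor bound, $\int_0^1|S_i|^2\lesssim R^{1+\eps}$ for $i=1,2$. Let $g\bx^{\be}=gx_{j_1}\cdots x_{j_k}$ be a term of $G$ of degree $k$. We apply Weyl differencing to $S_3$ in the variables $x_{j_1},\dots,x_{j_{k-1}}$, with steps $l_1,\dots,l_{k-1}$. The phase becomes affine, and the coefficient of $x_{j_k}$ is $\theta g\,\be!\,l_1\cdots l_{k-1}$. Summing over $x_{j_k}$ first, we get
\[
\Big|\frac{S_3(\theta)}{\Pi_3}\Big|^{2^{k-1}}\lesssim\frac1R\sum_{\substack{|l_i|\leqslant2KX_{j_i}\\1\leqslant i<k}}\min\big(X_{j_k},\|\theta\,dg\,\be!\,l_1\cdots l_{k-1}\|^{-1}\big).
\]
The terms with some $l_i=0$ contribute $\lesssim R^{-\sigma}$. For the others we use the divisor bound and the estimate \cite[Lemma 2.2]{Va}
\[
\sum_{l\leqslant M}\min(X,\|l\theta\|^{-1})\ll MX\Big(\frac1q+\frac1X+\frac q{MX}\Big)\log(2Mq),
\]
valid for $M,X\geqslant1$, $(a,q)=1$ and $|\theta-a/q|\leqslant q^{-2}$. On the minor arcs Dirichlet's theorem gives such a $q$ with $Q<q\leqslant R/Q$. Hence $S_3(\theta)\lesssim\Pi_3R^\eps Q^{-2^{1-k}}$ there. By the Cauchy--Schwarz inequality, the minor arcs contribute $\lesssim\Pi R^{\eps-1}Q^{-2^{1-k}}$.

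\emph{The major arcs.} Write $\theta=a/q+\beta$, split the variables into classes modulo $dq$, and compare each sum with an integral. This changes $S_1S_2S_3$ by $\lesssim\Pi Q^2R^{-\sigma}$. The major arcs have measure $O(Q^3/R)$, so their contribution is
\[
\sum_{q\leqslant Q}\mathcal A(q)\int_{|\beta|\leqslant Q/R}I(\beta)\dd\beta+O\big(K^{O(1)}\Pi R^{-1-\sigma/2}\big),
\]
where
\[
\mathcal A(q)=\sum_{\substack{a\bmod q\\(a,q)=1}}\int_{\br+d\widehat\Z^n}\mathrm e\Big(\frac{a\Psi(\bx)}q\Big)\dd\bx,\qquad I(\beta)=\int_{\cB}\mathrm e(\beta\Psi(\bx))\dd\bx.
\]
Both integrals are products of three factors. Let $i\in\{1,2\}$, and integrate first over one variable $x_{j_0}$ of $I_i$. In $\mathcal A(q)$ we get zero unless $q$ divides $da_i\prod_{j\in I_i\setminus\{j_0\}}x_j$. Thus the $i$-th factor is $\lesssim q^{-1+\eps}$. The differencing above reduces the third factor to the same situation and shows that it is $\lesssim q^{-2^{1-k}+\eps}$. In $I(\beta)$ the integral over $x_{j_0}$ is
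\[
\lesssim X_{j_0}^{1/4}\Big|\beta\prod_{j\in I_i\setminus\{j_0\}}x_j\Big|^{-3/4},
\]
so that the $i$-th factor is $\lesssim R(1+R|\beta|)^{-3/4}$. Altogether
\begin{equation}\label{tails}
\mathcal A(q)\lesssim q^{-1-2^{-k}},\qquad I(\beta)\lesssim\Pi(1+R|\beta|)^{-3/2}.
\end{equation}
We may therefore complete the sum and the integral, at a cost $\lesssim\Pi R^{-1}Q^{-2^{-k}}$. The completed sum is an absolutely convergent Euler product.

\emph{The local densities.} Fix a place $v$ and restrict the domain of integration at $v$ to $|x_j|_v\geqslant\eta$ for $j\in I_1$. There $\Psi$ is a submersion, and Fourier inversion identifies the local factor with the volume $\vol_v$ of the restricted domain. (The subvariety $x_1\cdots x_nG=0$ and the faces of the box meet $\Psi=0$ in sets of measure zero.) Now let $\eta\to0$. The volumes converge monotonically, and the local factors converge by dominated convergence. Indeed \eqref{tails} is uniform in the box, and at a prime the bounds for any two of the three factors suffice to make the local series $\lesssim1$. The same remark proves \eqref{padic}, on bounding the factor which contains $x_j$ trivially by $p^{-l}$.
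\end{proof}

\section{Geometry and the constants}\label{geom}

We return to the setting of Section~\ref{descent}. The measure $e^{-\pa\kappa{h_v}}|\varpi|_v$ on $\cT(\Q_v)$ is invariant under $T(\Q_v)$. Its quotient by the Haar measure $\prod_{i=1}^\rho|\dd\theta_i/\theta_i|_v$ is Peyre's measure $\tau_v$ on $V(\Q_v)$, see \cite{P1,Sal}. As $\Psi$ is zero or linear in some variable, $\cT$ is rational. Hence $V$ is stably rational, $V(\Q)\neq\varnothing$, and $\mathrm{Br}(V)=\mathrm{Br}(\Q)$. Peyre's constant is thus $\alpha\tau$, where
\[
\tau=\tau_\infty(V(\R))\prod_p\Big(1-\frac1p\Big)^\rho\tau_p(V(\Q_p))>0,
\]
the product being absolutely convergent.

\begin{lemma}\label{constants}
The measures \eqref{nuF} have the following properties.
\begin{enumerate}
\item[(a)] One has $\nu_C=\tau\dd t$.
\item[(b)] The right-hand sides of \eqref{Thetaloc} and \eqref{Thetanu} are equal.
\item[(c)] In the setting of Theorem~\ref{t2}, let $j\in J$ and $F=C\cap D_j^\perp$. Then the series in \eqref{gammaj} converges, and $Z_F(zD_j)=\tau(1/z+\gamma_j+O(z))$ as $z\to0^+$.
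\end{enumerate}
\end{lemma}

\begin{proof}
For $F=C$ the set $S$ is empty. The group $T(\Z_p)$ has volume $(1-1/p)^\rho$, and $\log|\cdot|_\infty$ maps the Haar measure of $T(\R)$ to $2^\rho\dd t$. This gives (a), by Lemma~\ref{param}(a).

By \eqref{nuF}, the right-hand side of \eqref{Thetanu} is $2^{-\rho}$ times the sum over $\bb$ of the $m_{\bb}$-volumes of the sets $\pa{\kappa+u}{h}\leqslant0$ in $\cT_{\bb}(\R)\times\Omega$. By \eqref{scale}, the subset $\pa{\kappa+u}{h_\infty}\leqslant w$ of $\cT_{\bb}(\R)$ has volume $e^w\sigma_\infty(\bb,u)$. We take $w=-\sum_p\pa{\kappa+u}{h_p}$ and integrate over $\Omega$ to obtain (b).

In (c) we have $S=\{j\}$, and $\bb$ is a non-zero integer $b$. Since $D_j$ is primitive, its kernel $T'$ is a direct factor of $T$ of dimension $\rho-1$, and $\cT_b\to U$ is a $T'$-torsor. We have $\varpi=\pm(\dd x_j/x_j)\wedge b\,\varpi_b$ along $\cT_b$. So the quotient of $|b|_ve^{-\pa\kappa{h_v}}|\varpi_b|_v$ by the Haar measure of $T'(\Q_v)$ is again $\tau_v$. The set $\cT_b(\Q_p)\cap\Omega_p$ is a $T'(\Z_p)$-torsor over the set of points of $U(\Q_p)$ whose lifts in $\Omega_p$ satisfy $|x_j|_p=|b|_p$. The product formula removes the factors $|b|_v$ and gives $e^{-\pa{D_j}h}=\prod_v\|x_j\|_v$. We now sum over $b$. The factor $2^{-\rho}$ cancels against $2^{\rho-1}$ from $T'(\R)$ and $2$ from the sign of $b$, and we find
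\begin{equation}\label{ZE}
Z_F(zD_j)=\tau\,\zeta(1+z)\,\E_\infty\|x_j\|_\infty^z\prod_p\frac{1-p^{-1-z}}{1-p^{-1}}\,\E_p\|x_j\|_p^z\qquad(z>0).
\end{equation}

The divisor $x_j=0$ is geometrically integral, because its class is primitive and extremal. For large $p$, the Lang--Weil estimate shows that the condition $p\mid x_j$ has probability $1/p+O(p^{-3/2})$ on $\Omega_p$. The condition $p^l\mid x_j$ has probability $O(p^{-l})$, by \eqref{padic} or trivially in the toric case. Hence the $p$-th factor in \eqref{ZE} is $1+O(p^{-5/4})$ for complex $|z|\leqslant1/4$. The finitely many other factors are holomorphic near $0$, since small negative powers of $\|x_j\|_v$ are integrable. All the factors equal $1$ at $z=0$, and (c) follows by logarithmic differentiation.
\end{proof}

\section{Proof of Theorem~\ref{t4}}\label{pt4}

The height attached to an effective divisor is bounded below away from its support. Hence the support of $\nu$ lies within a bounded distance of $C$. We study
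\[
Z(s):=\sum_{y\in\cU}H_{\kappa+s}(y)^{-1}=\int e^{-\pa st}\dd\nu(t),\qquad s\in\Pic(V)_\C.
\]
With $\widehat\phi(s):=\int\phi(v)e^{\pa sv}\dd v$, Fubini's theorem gives
\begin{equation}\label{laplace}
\widehat\phi(s)Z(s)=\int_{\cN}\nu[\phi](t)\,e^{-\pa st}\dd t
\end{equation}
if $Z(s)$ converges absolutely, or if $\phi\geqslant0$ and $s$ is real. Fix a smooth even function $\phi_0\geqslant0$ of integral $1$, supported in the unit ball. Put $f_F=\nu_F[\phi_0]$ for $F\neq\{0\}$, and $f=f_{\{0\}}=\nu[\phi_0]$.

\subsection{The density away from the boundary}
Let $\mathcal E$ be the set of primitive generators of the extremal rays of $\Eff(V)$. For a face $F\neq C$ put
\[
d_F(t):=\max\Big(0,\min_{E\in\mathcal E\cap F^\perp}\pa Et\Big),
\]
and put $d_C=+\infty$.

\begin{lemma}\label{density}
There is $\delta>0$ such that $f_F(t)=\tau+O(e^{-\delta d_F(t)})$ for all $t\in\cN$ and all faces $F$, including $\{0\}$.
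\end{lemma}

\begin{proof}
We use descending induction on $\dim F$, starting from $f_C=\tau$. Let $F\neq C$. Both $f_F$ and $d_F$ are invariant under $\langle F\rangle$, and the unit sphere of $\cN/\langle F\rangle$ is compact. So it suffices to show that every non-zero class modulo $\langle F\rangle$ has a representative $c$ such that the estimate holds on an open cone around $c$.

Adding a large vector from the relative interior of $F$, we may choose $c$ so that $\pa Ec>0$ for all $E\in\mathcal E\setminus F^\perp$, and so that $f_F(t)=f(t)+O(e^{-\delta|t|})$ on an open cone around $c$. (For $F=\{0\}$ there is nothing to arrange.)

If $c\notin C$, then $\pa Ec<0$ for some $E\in\mathcal E\cap F^\perp$. On a narrow cone around $c$ we then have $d_F=0$, and $f(t)=0$ for large $t$. So $f_F$ is bounded there, as required.

If $c\in C$, then $c$ lies in the relative interior of a face $F'\supsetneq F$. By \eqref{H} and the induction hypothesis, on a cone around $c$ we have
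\[
f_F(t)=f_{F'}(t)+O(e^{-\delta|t|})=\tau+O\big(e^{-\delta d_{F'}(t)}+e^{-\delta|t|}\big).
\]
This suffices, since $d_F\leqslant d_{F'}$ and $d_F(t)\ll|t|$.
\end{proof}

In particular no $\nu_F$ is zero, and $f$ is bounded. By \eqref{laplace}, $Z(s)$ converges absolutely when $\Re s$ lies in the interior of $\Eff(V)$.

\subsection{The meromorphic continuation}

\begin{lemma}\label{continuation}
There is $\delta>0$ such that $\Phi(s):=Z(s)\prod_{i=1}^r\pa s{c_i}$ extends holomorphically to the set of $s$ whose real part is at distance less than $\delta$ from $\Eff(V)$. It is $O((1+|s|)^{m+r})$ there, locally uniformly in $\Re s$.
\end{lemma}

\begin{proof}
Let $\mathcal D=\prod_{i=1}^r(-\partial_{c_i})$. A non-zero face $F$ contains some $c_i$, and $\nu_F$ is invariant under $\R c_i$. Thus $\nu_F[\mathcal D\phi]=0$ for every $\phi$. Finitely many of the cones $\Gamma$ of (H) cover $C\setminus\{0\}$, and outside their union $\nu[\mathcal D\phi](t)$ vanishes for large $t$. Therefore
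\begin{equation}\label{killed}
\nu[\mathcal D\phi](t)\ll\|\phi\|_{\mathcal C^{m+r}}\,e^{-\delta|t|}\qquad\text{for all }t\in\cN.
\end{equation}
Take $\phi_s(v)=\phi_0(v)e^{-\pa sv}$. Integration by parts gives $\widehat{\mathcal D\phi_s}(s)=\prod_i\pa s{c_i}$, and \eqref{laplace} becomes
\[
\Phi(s)=\int_{\cN}\nu[\mathcal D\phi_s](t)\,e^{-\pa st}\dd t.
\]
The integrand is entire in $s$. Each element of $\Eff(V)$ is bounded below on its support. The lemma now follows from \eqref{killed}.
\end{proof}

The next lemma determines the order of the poles.

\begin{lemma}\label{order}
Let $L$ be big, let $u$ lie on the boundary of $\Eff(V)$, and put $F=C\cap u^\perp$. Then $0<Z_F(u)<\infty$ and
\[
\lim_{z\to0^+}z^{\dim F}Z(u+zL)=\chi_F(L)Z_F(u).
\]
\end{lemma}

\begin{proof}
Identify $\cN/\langle F\rangle$ with a complement of $\langle F\rangle$. Write $t=t'+t''/z$, with $t'$ in this complement and $t''\in\langle F\rangle$. By \eqref{laplace},
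\[
z^{\dim F}\widehat{\phi_0}(u+zL)Z(u+zL)=\iint f(t'+t''/z)\,e^{-\pa u{t'}-z\pa Lt}\dd t'\dd t''.
\]
On $C$ we have $\pa ut\gg|t'|$ and $\pa Lt\gg|t|$. Since $f$ is bounded and supported near $C$, the integrand is $O(e^{-\eta|t'|-\eta|t''|})$ for some $\eta>0$, uniformly for $0<z\leqslant1$. If $t''$ is in the relative interior of $F$, then $f(t'+t''/z)\to f_F(t')$ by \eqref{H}. If $t''\notin F$, then $f(t'+t''/z)=0$ for small $z$. By dominated convergence the integral tends to the finite limit
\[
\chi_F(L)\int f_F(t')e^{-\pa u{t'}}\dd t'=\chi_F(L)\widehat{\phi_0}(u)Z_F(u).
\]
This is positive because $\nu_F\neq0$.
\end{proof}

\subsection{Collecting the residues}
Let $L_0$ be big. After scaling we may assume that $a(L_0)=1$. For $L$ near $L_0$ consider
\[
\mathcal Z_L(z):=\sum_{y\in\cU}H_L(y)^{-z}=\frac{\Phi(zL-\kappa)}{\prod_{i=1}^r(z/a_i(L)-1)}.
\]
Put $A=m+r$. By Lemma~\ref{continuation} there is $0<\sigma<1/2$ such that the numerator is holomorphic and $O(|z|^A)$ for $1-\sigma\leqslant\Re z\leqslant2$, uniformly for $L$ near $L_0$. We take $\sigma$ so small that each $a_i(L_0)$ is either $1$ or less than $1-2\sigma$. Put $\vartheta=\sigma/(A+2)$, and restrict $L$ so that $|a_i(L)-a_i(L_0)|<\vartheta/4$ for all $i$.

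For small $\eta>0$ choose smooth functions $w^-\leqslant\mathbf 1_{[0,1]}\leqslant w^+$ on $\R_{\geqslant0}$ which agree with $\mathbf 1_{[0,1]}$ outside $[1-\eta,1+\eta]$ and have $l$-th derivatives $O_l(\eta^{-l})$. In our strip their Mellin transforms are $1/z+O(\eta)$, and also $O(\eta^{-A-1}|z|^{-A-2})$. We apply Mellin inversion to $\sum_yw^\pm(H_L(y)/B)$ and move the line of integration from $\Re z=2$ to $\Re z=1-\sigma$. This gives
\[
N(L,B)=\frac1{2\pi i}\oint_{|z-1|=\vartheta/2}\mathcal Z_L(z)B^z\frac{\dd z}z+O\big(\eta B^{1+\vartheta/2}+\eta^{-A-1}B^{1-\sigma}\big).
\]
With $\eta=B^{-\vartheta}/2$, the error term is $O(B^{1-\vartheta/2})$, uniformly in $L$.

For $L=L_0$ the only possible pole inside the circle is $z=1$. By Lemma~\ref{order} with $u=L_0-\kappa$, its order is exactly $b(L_0)$. This proves \eqref{BMform}. For $L_0=\kappa$ we have $F=C$ and $Z_C(0)=\tau$, so the leading coefficient is $\alpha\tau$.

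Next let $L=L_0=\kappa+u$, with $u$ in the relative interior of $\Eff(V)\cap c_i^\perp$, so that $F=\R_{\geqslant0}c_i$. The pole is simple. Hence the limit \eqref{Theta} exists, and
\begin{equation}\label{res}
\Theta_i(u)=\chi_F(\kappa)Z_F(u)=\frac{\Phi(u)}{\prod_{j\neq i}\pa u{c_j}}.
\end{equation}
Integrating first along $\R c_i$ in \eqref{Thetanu} gives $\chi_F(\kappa)Z_F(u)$, which proves that formula. The last expression in \eqref{res} is the meromorphic continuation of $\Theta_i$.

Finally let $L_0=\kappa$. The contour integral is holomorphic in $L$ near $\kappa$. If the $a_i(L)$ are distinct, then by \eqref{res} the residue at $z=a_i(L)$ is $\Theta_i(a_i(L)L-\kappa)B^{a_i(L)}$. This proves \eqref{recipe} and \eqref{Pformula}, and completes the proof of Theorem~\ref{t4}.\qed

\subsection{The second coefficient}

\begin{prop}\label{second}
Assume {\rm(H)} and $\rho\geqslant2$. For $E\in\mathcal E$ put $F_E=C\cap E^\perp$. Then the limit $\beta_E:=\lim_{z\to0^+}(Z_{F_E}(zE)-\tau/z)$ exists, and the coefficient of $Y^{\rho-2}$ in $P_\kappa(Y)$ is
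\[
\frac1{(\rho-2)!}\Big(\sum_{E\in\mathcal E}\chi_{F_E}(\kappa)\beta_E-\tau\chi_C(\kappa)\Big).
\]
\end{prop}

\begin{proof}
Put $g=f-\tau\mathbf 1_C$. Since $\phi_0$ is even, $\widehat{\phi_0}(s)=1+O(|s|^2)$. So for $z\to0^+$,
\[
(1+O(z^2))Z(z\kappa)=\tau\chi_C(\kappa)z^{-\rho}+\int_{\cN}g(t)e^{-z\pa\kappa t}\dd t.
\]
Split $\cN$ into the regions $\cN_E$ on which $\pa Et$ is minimal among the elements of $\mathcal E$. Choose a lattice vector $v_E$ with $\pa E{v_E}=1$, and on $\cN_E$ write $t=\ell v_E+t''/z$ with $t''\in E^\perp$. There $g(t)\ll e^{-\delta|\ell|}$, by Lemma~\ref{density} and because $g$ is supported near $C$. If $t''$ is in the relative interior of $F_E$, then $t\in\cN_E$ for small $z$, and $g(t)$ tends to $f_{F_E}(\ell v_E)-\tau\mathbf 1_{\ell\geqslant0}$. Dominated convergence, as in Lemma~\ref{order}, gives
\[
z^{\rho-1}\int_{\cN_E}g(t)e^{-z\pa\kappa t}\dd t\longrightarrow\chi_{F_E}(\kappa)\int_\R\big(f_{F_E}(\ell v_E)-\tau\mathbf 1_{\ell\geqslant0}\big)\dd\ell.
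\]
The last integral equals $\beta_E$, because $\int_\R f_{F_E}(\ell v_E)e^{-z\ell}\dd\ell=\widehat{\phi_0}(zE)Z_{F_E}(zE)$. The Laurent expansion of $Z(z\kappa)$ therefore begins with
\[
\tau\chi_C(\kappa)z^{-\rho}+\sum_{E\in\mathcal E}\chi_{F_E}(\kappa)\beta_E\,z^{1-\rho}.
\]
We conclude by recalling that $P_\kappa(Y)$ is the residue of $Z(z\kappa)e^{zY}/(1+z)$ at $z=0$.
\end{proof}

\section{Proof of Theorems~\ref{t1} and~\ref{t2}}\label{pt1}

\begin{prop}\label{holds}
Let $V$ be as in Theorem~\ref{t1}. Then $U(\Q)$ satisfies Hypothesis {\rm(H)}, with $m=1$ and with the measures \eqref{nuF}.
\end{prop}

Theorem~\ref{t1} follows from this proposition, Theorem~\ref{t4} and Lemma~\ref{constants}(a),(b). The formula for $P$ in Theorem~\ref{t2} follows from Proposition~\ref{second}, since $\beta_{D_j}=\tau\gamma_j$ by Lemma~\ref{constants}(c). For $v\in\cN$, the divergence theorem applied to the vector field $e^{-\pa\kappa t}v$ on $C$ gives $\pa\kappa v\chi_C(\kappa)=\sum_E\pa Ev\chi_{F_E}(\kappa)$. This is the identity $\sum_j\lambda_jD_j=\kappa$.

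It remains to prove Proposition~\ref{holds}. In view of Lemma~\ref{constants}(a), we only have to check \eqref{H}. Fix $F$, $c$ and $S$ as in \S\ref{fibres}. We may assume that $|t|$ is large. We put $X_j=e^{\pa{D_j}t}$ and $R=e^{\pa Dt}$, so that
\[
e^{\pa\kappa t}=X_1\cdots X_n/R.
\]

\subsection{Initial manipulations}
Let $\psi(v)=\phi(v)e^{-\pa\kappa v}$. For $\br\in\mathcal R$ put $w_{\br}=\psi(h_\infty+h_{\br})$ on $\cT(\R)$, and extend it by zero to the other real zeros of $\Psi$. The map $h_\infty$ is proper and locally Lipschitz. Hence $w_{\br}$ is supported in a fixed cube $[-M,M]^n$, and both its supremum and its Lipschitz constant are $O(\|\phi\|_{\mathcal C^1})$.

From now on $d$ denotes a squarefree integer coprime to $q_0$. For a fixed class $\br$ and a bounded function $w$ supported in the cube, put
\[
\Sigma_d(w,t)=e^{-\pa\kappa t}\!\!\sum_{\bx\in\cT^\circ(\Q)\cap\Z^n}\!\!w(e^{-t}\bx),\qquad
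\Lambda_d(w,t)=e^{-\pa\kappa t}\sum_{\bb}\int w(e^{-t}\bx_\infty)\dd m_{\bb}(\bx).
\]
Here the sum and the integrals are restricted by the conditions $\bx\equiv\br\pmod{q_0}$ and $d\mid\mathcal M(\bx)$. We omit $w$ when it is the indicator function of the cube. By Lemma~\ref{param} and M\"obius inversion,
\begin{equation}\label{mobius}
\begin{split}
\nu[\phi](t)&=2^{-\rho}\sum_{\br\in\mathcal R}\sum_d\mu(d)\Sigma_d(w_{\br},t),\\
\nu_F[\phi](t)&=2^{-\rho}\sum_{\br\in\mathcal R}\sum_d\mu(d)\Lambda_d(w_{\br},t).
\end{split}
\end{equation}
The second identity requires that $\sum_d\Lambda_d(t)$ be finite, which is shown in \eqref{tailL}.

\subsection{Applying Lemma~\ref{circle}}
We claim that there are a convex open cone $\Gamma\ni c$ and $A_1,\delta_1>0$ such that
\begin{equation}\label{box}
\Sigma_d(w,t)-\Lambda_d(w,t)\ll d^{A_1}e^{-\delta_1|t|}\qquad(t\in\Gamma)
\end{equation}
uniformly over the indicator functions $w$ of boxes contained in the cube.

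On a fixed small cone around $c$ we have $\log X_j\asymp|t|$ for $j\notin S$, and in Case A also $\log R\asymp|t|$. Given $\eta>0$, we can shrink this cone so that $|\log X_j|\leqslant\eta|t|$ for $j\in S$. Then at most $e^{O(\eta|t|)}$ vectors $\bb$ contribute, and their coordinates are at most $e^{O(\eta|t|)}$.

Consider Case A. Every monomial $\bx^{\be}$ of $\Psi$ satisfies $\prod_jX_j^{e_j}=R$. So Lemma~\ref{circle} applies to $\Psi_{\bb}$ and to each class modulo $q_0d$, with $K\ll de^{O(\eta|t|)}$ and with a value of $\sigma$ independent of $\eta$. We sum over $\bb$ and over the $O(d^n)$ classes, and divide by $e^{\pa\kappa t}$. The resulting error is $O(d^{O(1)}e^{O(\eta|t|)}R^{-\delta})$, where $\delta$ and the constants in the exponents do not depend on $\eta$.

In Case B we count, for each $\bb$, the points of a box in a residue class, with no equation. This gives an error $O(d^{O(1)}e^{O(\eta|t|)}/\min_{j\notin S}X_j)$. In both cases \eqref{box} follows on fixing $\eta$ small enough.

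\subsection{Resolving the coprimality conditions}
We next show that, for all $K\geqslant1$,
\begin{equation}\label{tailS}
\sum_d\Sigma_d(t)\ll e^{\eps|t|},\qquad\sum_{d>K}\Sigma_d(t)\ll e^{\eps|t|}K^{-1/n^2}.
\end{equation}
A given $\bx$ is counted for $O(e^{\eps|t|})$ values of $d$. If one of them exceeds $K$, then by \eqref{two} we have $\gcd(x_i,x_j)>K_0:=K^{1/n^2}$ for some $i\neq j$. We shall use repeatedly that $[-MX_j,MX_j]$ contains at most $2MX_j/l$ non-zero multiples of $l$. In the toric case this gives \eqref{tailS} at once, since $\sum_{l>K_0}l^{-2}\ll1/K_0$.

Let $\Psi\neq0$. There are $O(\prod_{j\notin I_2}X_j)=O(e^{\pa\kappa t})$ choices for the variables outside $I_2$. They determine the non-zero product of the remaining ones, for which there are then $O(e^{\eps|t|})$ choices. This proves the first bound. It also saves a factor $K_0$ for the pairs $i,j\notin I_2$, and by symmetry for the pairs $i,j\notin I_1$. Finally let $i\in I_1$ and $j\in I_2$. Then $l=\gcd(x_i,x_j)$ divides the value of $G$, which is non-zero on $\cT^\circ$. Once the variables of $I_3$ are chosen there are $O(e^{\eps|t|})$ possibilities for $l$, and the condition $l\mid x_i$ saves a factor $l>K_0$. This proves \eqref{tailS}.

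We deduce the corresponding bound for $\Lambda_d$ by a scaling argument. Put $\vartheta=\delta_1/(n+A_1+2)$, and let $t\in\Gamma$ and $K\geqslant e^{\vartheta|t|}$. Choose $\lambda\geqslant0$ such that $t'=t+\lambda c\in\Gamma$ satisfies $e^{\vartheta|t'|}=K$. By \eqref{scale} we have $\Lambda_d(t)=\Lambda_d(t')$. Applying \eqref{box} and \eqref{tailS} at $t'$, we get
\[
\sum_{K<d\leqslant2K}\Lambda_d(t)\ll e^{\eps|t'|}K^{-1/n^2}+K^{A_1+1}e^{-\delta_1|t'|}\ll K^{-1/(2n^2)}.
\]
Summing over dyadic ranges gives
\begin{equation}\label{tailL}
\sum_{d>K}\Lambda_d(t)\ll K^{-1/(2n^2)}\qquad(t\in\Gamma,\ K\geqslant e^{\vartheta|t|}).
\end{equation}

\subsection{Regrouping the contributions}
Let $t\in\Gamma$ and $K=e^{\vartheta|t|}$. Divide the cube into $O(K^n)$ boxes of side at most $1/K$. On the zeros of $\Psi$ in each box, $w_{\br}$ is constant up to $O(\|\phi\|_{\mathcal C^1}/K)$. By \eqref{box},
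\[
\Sigma_d(w_{\br},t)-\Lambda_d(w_{\br},t)\ll\|\phi\|_{\mathcal C^1}\big(K^nd^{A_1}e^{-\delta_1|t|}+K^{-1}\Sigma_d(t)\big).
\]
By \eqref{tailS} and the choice of $\vartheta$, the sum of these errors over $d\leqslant K$ is $O(\|\phi\|_{\mathcal C^1}e^{\eps|t|}/K)$. The terms $d>K$ in \eqref{mobius} are bounded by \eqref{tailS} and \eqref{tailL}. Hence
\[
\nu[\phi](t)-\nu_F[\phi](t)\ll\|\phi\|_{\mathcal C^1}\,e^{-\vartheta|t|/(2n^2)}\qquad(t\in\Gamma),
\]
which proves Proposition~\ref{holds}.\qed

\section{Proof of Theorem~\ref{t3}}\label{pt3}

By \cite{BBS2} (see also \cite[\S\S2.2 and 7]{BD}), the threefold has a crepant resolution $V$ with Cox coordinates $v_i,d_i,z_i$, for $1\leqslant i\leqslant3$, and relation
\[
v_1d_1+v_2d_2+v_3d_3=0.
\]
The map to $\PP^2\times\PP^2$ is given by $x_i=v_iz_i$ and $y_i=z_id_1d_2d_3/d_i$. The $d_i$ and $z_i$ are the Cox coordinates of the split del Pezzo surface of degree $6$, and $V$ is a $\PP^1$-bundle over it. All this holds over $\Z$, and at the finite places our height is given by this smooth model.

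\emph{The weights $\lambda_j$.} The classes $\deg d_1$, $\deg d_2$, $\deg d_3$, $D$ and $\deg z_i-\deg d_i$ (which is independent of $i$) form a basis of $\Pic(V)$. Let $t_1,t_2,t_3,m,k$ be the corresponding coordinates on $\cN$. Then $\kappa=2m+3k+t_1+t_2+t_3$, and $C$ is given by
\[
t_i\geqslant0,\qquad m-t_i\geqslant0,\qquad k+t_i\geqslant0\qquad(1\leqslant i\leqslant3).
\]
These forms are the degrees of $d_i$, $v_i$ and $z_i$. They are primitive and define nine distinct facets, so Theorem~\ref{t2} applies.

Let $C_0$ be the cone $k=0$, $0\leqslant t_i\leqslant m$. Then $C$ is the union of $C_0+\R_{\geqslant0}(0,0,0,0,1)$ and $C_0+\R_{\geqslant0}(1,1,1,1,-1)$, and $\kappa$ takes the values $3$ and $2$ on these two vectors. The integrals of $e^{-\kappa}$ over $C_0$ and over its facets $t_1=0$ and $t_1=m$ are respectively
\[
\int_0^1y(1-y)^3\dd y=\frac1{20},\quad\int_0^1y(1-y)^2\dd y=\frac1{12},\quad\int_0^1y^2(1-y)^2\dd y=\frac1{30}.
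\]
Thus $\chi_C(\kappa)=(\frac13+\frac12)\frac1{20}=\frac1{24}$ and $\alpha=\frac1{576}$. The facets attached to $d_i$, $v_i$ and $z_i$ give $\frac13\cdot\frac1{12}$, $\frac56\cdot\frac1{30}$ and $\frac12\cdot\frac1{12}$. The weights are therefore $\frac23$ for $d_i$ and $v_i$, and $1$ for $z_i$. Their sum is $7$.

\emph{The finite places.} We have $\#V(\mathbb F_p)=(p+1)(p^2+4p+1)$. A section $s$ with smooth divisor $E$ satisfies
\[
\E_p\log\|s\|_p=-\frac{\#E(\mathbb F_p)}{\#V(\mathbb F_p)}\cdot\frac{p\log p}{p-1}.
\]
The divisors $v_i=0$ are sections of the $\PP^1$-bundle. They have $p^2+4p+1$ points and total weight $2$. The other six divisors are $\PP^1$-bundles over $\PP^1$. They have $(p+1)^2$ points and total weight $5$. This gives the sum over primes in $\mathfrak c$.

\emph{The real place.} The weighted product of the norms of the nine coordinates is
\[
\Delta=\frac{|x_1x_2x_3|^{2/3}|y_1y_2y_3|^{1/3}}{\max_i|x_i|^2\max_i|y_i|}.
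\]
Put $W(z)=\int_{V(\R)}\Delta^z\dd\tau_\infty$. We integrate the $z$-th power of the numerator of $\Delta$ against the Leray form of \eqref{eq}, over the region $|x_i|,|y_i|\leqslant1$. By bihomogeneity the result is $2W(z)/(1+z)^2$. On the other hand, the substitution $x_i=u_iy_i$ turns the equation into $u_1+u_2+u_3=0$ and the Leray form into $\dd y_1\dd y_2\dd y_3\dd u_1\dd u_2$. Integrating over $|y_i|\leqslant1/[u_i]$, we obtain
\[
W(z)=\frac4{1+z}\iint_{\R^2}\prod_{i=1}^3\frac{|u_i|^{2z/3}}{[u_i]^{1+z}}\dd u_1\dd u_2 .
\]
Hence $\tau_\infty(V(\R))=4\mathcal I$. By symmetry in $u_1,u_2,u_3$ we get
\[
\E_\infty\log\Delta=W'(0)/W(0)=\mathcal J/\mathcal I-1.
\]
Inserting these values into Theorem~\ref{t2} completes the proof.\qed

\begin{remark}
The vector $(0,0,0,0,1)$ spans an extremal ray of $C$. It corresponds to the pencil of planes $[x_1/y_1:x_2/y_2]$ and falls under Case B. The series \eqref{Thetaloc} for this ray runs over the integer solutions of $v_1d_1+v_2d_2+v_3d_3=0$, so it is a weighted form of the ``parabolic Eisenstein series'' of \cite{BD}. This matches the observation made in \cite[\S7.3]{BD} that the holomorphic part of that series contributes a term of size $B$.
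\end{remark}

\end{document}
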